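\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\Brig}{\mathbf{B}_{\mathrm{rig},K}^{\dagger,s}}
\newcommand{\Drig}{D_{\mathrm{rig}}^{\dagger}}
\newcommand{\Ddif}{D_{\mathrm{dif}}^{+,n}}
\newcommand{\Dcrys}{D_{\mathrm{crys}}}
\newcommand{\DdR}{D_{\mathrm{dR}}^{+}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}
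\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Properness of the Hilbert eigenvariety: a short proof]
{A Short Proof of the Properness of the Cuspidal Hilbert Eigenvariety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the cuspidal Hilbert eigenvariety of Andreatta--Iovita--Pilloni satisfies the
Buzzard--Calegari valuative criterion over weight space, for every totally real field and every
prime $p$. Zhu recently obtained this under a condition on Sen polynomials, and also when there is
a single prime above $p$. Our proof needs neither assumption and is much shorter. It expands a
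crystalline period at a singular point of its differential equation and applies the Schwarz lemma
on an annulus.
\end{abstract}

\keywords{Hilbert eigenvarieties, properness, $(\varphi,\Gamma)$-modules, $p$-adic differential equations}
\subjclass[2020]{Primary 11F33; Secondary 11F41, 11F80, 12H25}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{Background}
Coleman and Mazur \cite{CM} asked whether a family of finite slope eigenforms over a punctured disc
can acquire infinite slope at the puncture. Buzzard and Calegari \cite{BuC} call an eigenvariety
\emph{proper} when this cannot happen, and they proved that the $2$-adic eigencurve of tame level
$1$ is proper. Calegari \cite{Cal} then treated integral weights. The general eigencurve was treated
by Diao and Liu \cite{DL} using Galois representations, and later by Ye \cite{Ye} using modular
curves. For the cuspidal Hilbert eigenvariety of \cite{AIP}, Hattori \cite{Hat} obtained properness
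at certain integral weights when $p$ is unramified with residue degrees at most two. The closest
work to ours is that of Zhu \cite{Zhu}, who extended the method of Diao and Liu to totally real
fields.

\subsection{Main result}
Let $F$ be a totally real field, $p$ a prime, and $N\geq4$ an integer prime to $p$. Let
$\wt\colon\cE\to\cW$ be the cuspidal Hilbert eigenvariety of tame level $N$ with its weight map,
over a finite extension $E$ of $\Qp$ that splits $F$.

\begin{theorem}\label{thm:main}
Write $\cD$ for the closed unit disc over a finite extension $E'$ of $E$, and $\cD^*$ for the
complement of its origin. For any morphisms $h\colon\cD^*\to\cE$ and $h'\colon\cD\to\cW$ with
$\wt\circ h=h'|_{\cD^*}$, there is a morphism $\widetilde h\colon\cD\to\cE$ with
$\widetilde h|_{\cD^*}=h$ and $\wt\circ\widetilde h=h'$.
\end{theorem}

\begin{remark}
The main theorem of \cite{Zhu} (Theorem 8.1 there) has the same conclusion under either of two
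extra assumptions. One is that, for each $\fp\mid p$, a certain factor $Q_\fp(T)_\tau$ of the Sen
polynomial satisfies $h^*Q_\fp(j)_\tau\neq0$ for some $\tau$ and all integers $j\leq0$. The other is
that $F$ has only one prime above $p$. Theorem~\ref{thm:main} contains both cases.
\end{remark}

\subsection{Ideas of the proof}
As in \cite{DL,Zhu}, the problem reduces to a local one. We are given a rank two family of local
Galois representations over $\cD$ and a function $\alpha$, such that each fibre over $\cD^*$ has a
crystalline period with Frobenius eigenvalue $\alpha$. We must rule out $\alpha(0)=0$.

A period solves a linear differential equation on an annulus. The coefficients of this equation
depend holomorphically on the parameter $z\in\cD$, even at $z=0$. If the equation has a full set of
formal solutions at its singular points, then the fibres are de Rham with bounded weights. Their
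slopes are then bounded, and we are done.

Otherwise, the formal solution at some singular point $y$ is unique up to a scalar. Take a period
$e$ over a small circle around $z=0$, and scale it so that its first few Taylor coefficients at $y$
are holomorphic inside the circle and do not all vanish at $z=0$. The first $k$ coefficients then
have an explicit common denominator $P_k(z)$. Frobenius relates $y$ to a second point $y'$, and if
$\alpha(0)=0$, the expansion at $y'$ has a pole at $z=0$. The coefficient of a suitable negative
power of $z$ in $P_ke$ therefore vanishes to order $k$ at $y$ without being small at $y'$. For
suitable large $k$ this contradicts the Schwarz lemma.

\subsection{Relation to earlier proofs}
This argument replaces the theory of $\tau_0$-finite slope subspaces and the comparison of de Rham
and crystalline periods in families \cite[\S\S2--3]{Zhu}. It also replaces the separate geometric
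proof for a single prime above $p$, which rests on base change for overconvergent forms and a
decomposition of the spectral variety \cite[\S\S5--6]{Zhu}. We need no new variant of the Herr
complex, no integrality of Hecke eigenvalues, and no interpolation of Sen polynomials over $\cE$.
No result of \cite{Zhu} or \cite{DL} is used. The deep theorems that we quote are standard inputs of
\cite{Zhu} as well, with one addition: the $p$-adic monodromy theorem, applied to individual
representations.

Several ideas are borrowed. The reduction to a local problem, and the idea of examining the
negative Laurent coefficients of a period, are due to Diao and Liu. The interpolation of periods
goes back to Kisin \cite{Kis}, and we obtain it from \cite{KPX}. Sections~\ref{sec:eigen}
and~\ref{sec:galois} are condensed versions of arguments that also appear in
\cite[\S\S6--7 and Appendix A]{Zhu}, where the one behind Proposition~\ref{prop:pointwise} is
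credited to McDonald \cite{McD}. The formula that turns an odd pseudo-character into a
representation is due to Wiles \cite{Wil}; compare \cite[Theorem 5.1.2]{CM}. What is new here is
the dichotomy above and the use of the Schwarz lemma.

\subsection{Structure of the paper}
Section~\ref{sec:families} recalls the $p$-adic Hodge theory that we use, and
Section~\ref{sec:local} proves the local theorem. Sections~\ref{sec:eigen} and~\ref{sec:galois}
verify its hypothesis on $\cE$. Section~\ref{sec:proof} deduces Theorem~\ref{thm:main}.

\medskip
\noindent\textbf{Notation and conventions.}
We take $v_p(p)=1$ and $|p|=p^{-1}$, and write $\|\cdot\|$ for the supremum norm on an affinoid.
Points of rigid spaces are closed points, and $k(x)$ is the residue field at $x$. A \emph{family} of
representations is a vector bundle with a continuous linear group action; subscripts denote its
fibres and base changes. The cyclotomic character has Hodge--Tate weight $+1$. Class field theory
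sends uniformizers to geometric Frobenius elements.

\section{Families of \texorpdfstring{$p$}{p}-adic representations}\label{sec:families}

Let $K/\Qp$ be a finite extension of residue degree $f$. Put $K_n=K(\mu_{p^n})$ for
$1\leq n\leq\infty$, and $\Gamma_K=\Gal(K_\infty/K)$. Let $K_0'$ be the largest unramified extension
of $\Qp$ inside $K_\infty$. Its degree $f'$ is a multiple of $f$.

\subsection{Periods}
For large $s$, Berger's ring $\Brig$ is the ring of analytic functions on a half-open annulus
$r(s)\leq|X|<1$ over $K_0'$. Let $V$ be a family of representations of $G_K$ over a $\Qp$-affinoid
algebra $A$. For large $s$, it gives a finite projective $\Brig\widehat\otimes_{\Qp}A$-module $D^s$
of the same rank, with a semilinear action of $\Gamma_K$ and an equivariant isomorphism
$\varphi^*D^s\cong D^{ps}$. The union of the $D^s$ is the $(\varphi,\Gamma_K)$-module $\Drig(V)$.
Its formation commutes with base change in $A$ \cite{BeC,KL}. For $\alpha\in A^\times$, put
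\[
\Per(V,\alpha)=\Drig(V)^{\varphi^f=\alpha,\ \Gamma_K=1}.
\]
When $A$ is a field, $\Per(-,\alpha)$ is left exact and commutes with finite extensions of $A$.

\begin{lemma}\label{lem:periods}
Let $V$, $\alpha$ and $s$ be as above.
\begin{enumerate}
\item The set of $x\in\Sp A$ with $\Per(V_x,\alpha(x))\neq0$ is Zariski closed.
\item If this set is all of $\Sp A$ and $A$ is a domain, then $\Per(V,\alpha)\neq0$.
\item $\Per(V,\alpha)\subset D^s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give $\Drig(V)^{\oplus f}$ the diagonal action of $\Gamma_K$ and the Frobenius
\[
(d_1,\dots,d_f)\longmapsto(\alpha^{-1}\varphi d_f,\ \varphi d_1,\dots,\varphi d_{f-1}).
\]
This is a $(\varphi,\Gamma_K)$-module whose $H^0$ is $\Per(V,\alpha)$. By
\cite[Theorems 4.4.3 and 4.4.5]{KPX}, the cohomology of a $(\varphi,\Gamma_K)$-module over $A$ is
computed, compatibly with all affinoid base changes, by a complex $C^0\to C^1\to C^2$ of finite
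projective $A$-modules. So the set in (1) is the locus where $C^0\otimes k(x)\to C^1\otimes k(x)$ is
not injective. It is locally cut out by minors, which gives (1). In the situation of (2) these
minors vanish, so $C^0\to C^1$ is not injective.

For (3), the usual left inverse $\psi$ of $\varphi$ maps $D^{ps'}$ to $D^{s'}$ for every $s'\geq s$.
A period $e$ satisfies $e=\alpha\psi^f(e)$, and iterating this identity puts $e$ in $D^s$.
\end{proof}

\subsection{The differential equation}
Fix $s$. For large $n$, the localization map $\iota_n\colon\Brig\to K_n[[t]]$ identifies $K_n[[t]]$
with the completed local ring of the annulus at a point where $|X|>r(s)$. Moreover
$\iota_{n+1}\circ\varphi=\iota_n$; see \cite[\S\S I.2, II.1]{Ber08}. The base change of $D^s$ along
$\iota_n$ is a finite projective $(K_n\otimes_{\Qp}A)[[t]]$-module $\Ddif(V)$. The Lie algebra of
$\Gamma_K$ acts on it by a $K_n\otimes_{\Qp}A$-linear operator $\nabla$, which satisfies the Leibniz
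rule for $t\,d/dt$. The image of any period is killed by $\nabla$.

\begin{theorem}[Fontaine, Berger; see {\cite[\S\S3, 5]{Ber02}}]\label{thm:berger}
Let $W$ be a representation of $G_K$ over a finite extension of $\Qp$.
\begin{enumerate}
\item If $\Ddif(W)[1/t]$ is spanned by vectors killed by $\nabla$, then $W$ is de Rham. Its
Hodge--Tate weights are the eigenvalues of $\nabla$ on $\Ddif(W)/t$.
\item If $W$ is de Rham with Hodge--Tate weights $\leq0$, then $\Dcrys(W)=\Drig(W)^{\Gamma_K}$,
compatibly with $\varphi$.
\item If $W$ is de Rham, then it is potentially semistable.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:slope}
If $W$ is de Rham with Hodge--Tate weights in $[-k,0]$ and $\Per(W,\alpha)\neq0$, then
$v_p(\alpha)\leq fk$.
\end{corollary}

\begin{proof}
View $W$ as a $\Qp$-representation. By (3), it becomes semistable over a finite extension of $K$.
The resulting filtered module is weakly admissible, so its Newton polygon lies above its Hodge
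polygon and has the same endpoints. Hence all slopes of $\varphi$ lie in $[0,k]$. By (2),
$v_p(\alpha)/f$ is one of these slopes.
\end{proof}

\section{Periods over a punctured disc}\label{sec:local}

\subsection{The setup and goal}
In this section $E$ is any finite extension of $\Qp$. Put
\[
S=E\langle z\rangle,\qquad R=E\langle z,z^{-1}\rangle,\qquad \cD=\Sp S,\qquad
\cD^*=\cD\setminus\{0\}.
\]
The ring $S$ is a principal ideal domain, and $R$ is a domain that is flat over $S$.

\begin{theorem}\label{thm:local}
Let $V$ be a rank two family of representations of $G_K$ over $\cD$, and let
$\alpha\in\cO(\cD^*)^\times$. If $\Per(V_x,\alpha(x))\neq0$ for every $x\in\cD^*$, then
$\alpha^{-1}\in S$.
\end{theorem}

\subsection{Three elementary lemmas}

\begin{lemma}\label{lem:disc}
A bounded analytic function on $\cD^*$ lies in $S$. A unit of $\cO(\cD^*)$ lies in $z^mS^\times$ for
some $m\in\Z$.
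\end{lemma}

\begin{proof}
If $\sum a_iz^i$ is bounded, then $|a_i|r^i$ stays bounded as $r\to0$, so $a_i=0$ for $i<0$. If
$u=\sum a_iz^i$ has no zeros, its Newton polygon shows that one term $a_mz^m$ strictly dominates
at every radius in $(0,1]$. Then $z^{-m}u$ and its inverse are both bounded.
\end{proof}

\begin{lemma}[Schwarz lemma]\label{lem:schwarz}
Let $\cB$ be a closed annulus $r_1\leq|X|\leq r_2$ over $E$, and let $y,y'\in E$ have absolute
values in $(r_1,r_2)$. There is a constant $c<1$ with the following property. If $\beta\in\cO(\cB)$
vanishes to order at least $k$ at $y$, then the coefficient of $(X-y')^i$ in its Taylor series at
$y'$ has absolute value at most $|y'|^{-i}c^k\|\beta\|$.
\end{lemma}

\begin{proof}
Write $r=|y'|=r_1^\theta r_2^{1-\theta}$ with $0<\theta<1$. The Gauss norms
$|\sum b_jX^j|_\rho=\max_j|b_j|\rho^j$ are multiplicative and satisfy
$|u|_r\leq|u|_{r_1}^\theta|u|_{r_2}^{1-\theta}$. For $u=X-y$, the ratio of the two sides is
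\[
c=\frac{\max(r,|y|)}{|y|^\theta r_2^{1-\theta}}<1.
\]
Factoring $(X-y)^k$ out of $\beta$ gives $|\beta|_r\leq c^k\|\beta\|$. If $\beta=\sum b_jX^j$, the
Taylor coefficient in question is $\sum_j\binom{j}{i}b_j(y')^{j-i}$, whose absolute value is at most
$r^{-i}|\beta|_r$.
\end{proof}

\begin{lemma}\label{lem:divisors}
Let $k_0,l\geq0$ be integers. Let $\kappa\in S$ satisfy $\|\kappa-\kappa(0)\|\leq p^{-l}$ and
$\kappa(0)\notin\Z_{\geq k_0}$. Put $P_k=\prod_{k_0\leq j<k}(j-\kappa)$. Then
\[
|P_k(0)|\geq p^{-k/p^l}\,\|P_k\|\qquad\text{for infinitely many }k.
\]
\end{lemma}

\begin{proof}
Put $\lambda=\kappa(0)$. Call $k\geq k_0$ a \emph{record} if $|k-\lambda|\leq|j-\lambda|$ for all
$k_0\leq j\leq k$. Thus $k_0$ is a record. If $k$ is a record, then
$|k+p^i-\lambda|=|k-\lambda|$ for large $i$. So there is a least $k'>k$ with
$|k'-\lambda|\leq|k-\lambda|$, and it is again a record. Hence there are infinitely many records.

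Let $k$ be a record and $k_0\leq j<k$. Then $|k-j|\leq|j-\lambda|$ and
$\|j-\kappa\|\leq\max(|j-\lambda|,p^{-l})$. Therefore
\[
\frac{|P_k(0)|}{\|P_k\|}\ \geq\prod_{k_0\leq j<k}\min\bigl(1,p^l|k-j|\bigr)
\ \geq\ \prod_{i=1}^{k}\min\bigl(1,p^l|i|\bigr)
=\bigl|\lfloor k/p^l\rfloor!\bigr|\ \geq\ p^{-k/p^l}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}
By Lemma~\ref{lem:disc}, $\alpha\in z^mS^\times$ for some $m$. We assume $m>0$ and derive a
contradiction.

\medskip
\noindent\textbf{Step 1: the recursion.}
Fix $s$ and $n$ large enough for $V$, and enlarge $E$ to contain all conjugates of $K_{n+f'}$. Then
$\Brig\otimes_{\Qp}E$ is the ring of functions on a disjoint union $\cA$ of $f'$ annuli over $E$,
which $\varphi$ permutes cyclically. We view $D^s$ as a vector bundle on $\cA\times\cD$.

For each embedding $\sigma\colon K_n\to E$, the map $\sigma\iota_n$ is Taylor expansion at a point
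$y_\sigma\in\cA(E)$. The completion of $D^s$ along $\{y_\sigma\}\times\cD$ is the $\sigma$-component
$D_\sigma$ of $\Ddif(V)$. It is free of rank two over $S[[t]]$, because $S$ is principal. In a basis
we have $\nabla=t\,d/dt+\sum_{i\geq0}\Theta_it^i$, with matrices $\Theta_i\in M_2(S)$ depending on
$\sigma$. The equation $\nabla(\sum e_jt^j)=0$ reads
\begin{equation}\label{eq:recursion}
(j+\Theta_0)\,e_j=-\sum_{i=1}^{j}\Theta_i\,e_{j-i}\qquad(j\geq0).
\end{equation}
Choose $k_0\geq1$ such that $\det(j+\Theta_0)$ is nonzero at $z=0$ for all $j\geq k_0$ and all
$\sigma$. Let $M_\sigma$ be the kernel of $\nabla$ on the finite free $S$-module $D_\sigma/t^{k_0}$.
The quotient by $M_\sigma$ is torsion-free, so $M_\sigma$ is a direct summand.

\medskip
\noindent\textbf{Step 2: some $M_\sigma$ has rank at most one.}
Suppose not, and let $x\in\cD^*$. For each $\sigma$, the equations \eqref{eq:recursion} with $j<k_0$
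then have two independent solutions over $k(x)$. This system is block triangular, so
\[
\sum_{0\leq j<k_0}\dim\ker\bigl(j+\Theta_0(x)\bigr)\geq2 .
\]
Thus both eigenvalues of $\Theta_0(x)$ lie in $\{0,-1,\dots,1-k_0\}$. In particular $j+\Theta_0(x)$
is invertible for $j\geq k_0$, and the two solutions extend to solutions in $k(x)[[t]]^2$. They are
independent over the field of constants $k(x)$, hence over $k(x)((t))$. By
Theorem~\ref{thm:berger}(1), $V_x$ is de Rham with weights in $[-k_0,0]$. Corollary~\ref{cor:slope}
gives $v_p(\alpha(x))\leq fk_0$ for all $x\in\cD^*$, which is impossible since $m>0$.

\medskip
\noindent\textbf{Step 3: a normalized period on a small circle.}
Fix $\sigma$ such that $M_\sigma$ has rank at most one, and put $y=y_\sigma$. Extend $\sigma$ to
$K_{n+f'}$, and let $y'\in\cA(E)$ be the point given by $\sigma\iota_{n+f'}$. We have
$\iota_{n+f'}\circ\varphi^{f'}=\iota_n$, and $\varphi^{f'}$ is the identity on $K_0'$. So $y$ and
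$y'$ lie on the same annulus of $\cA$. Choose a closed subannulus $\cB$ as in
Lemma~\ref{lem:schwarz}, let $c<1$ be its constant, and choose $l$ with
\begin{equation}\label{eq:l}
c<p^{-1/p^l}.
\end{equation}
Now replace $\cD$ by a smaller disc around $0$ and rescale $z$, so that
\begin{equation}\label{eq:small}
\|\tr\Theta_0-\tr\Theta_0(0)\|\leq p^{-l}.
\end{equation}
This flat base change does not affect $m$, $s$, $k_0$, $\cB$, $c$ or the rank of $M_\sigma$.

By Lemma~\ref{lem:periods}, there is a nonzero $e\in\Per(V_R,\alpha)$, and it is a section of $D^s$
over $\cA\times\Sp R$. The operator $\varphi$ is injective and preserves $\Per(V_R,\alpha)$.
Replacing $e$ by some $\varphi^i(e)$, we may thus assume that $e$ is nonzero over the annulus
containing $y$. By the identity theorem, its expansion $\sum e_jt^j$ at $y$ is nonzero. The vectors
$e_j\in R^2$ satisfy \eqref{eq:recursion}.

Let $j_0$ be the least index with $e_{j_0}\neq0$. Then $\det(j_0+\Theta_0)=0$, so $j_0<k_0$. Hence
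$e\bmod t^{k_0}$ is nonzero, and by flatness it lies in $M_\sigma\otimes_SR$. It follows that
$M_\sigma$ has rank one. A generator $v$ of $M_\sigma$ is nonzero at $z=0$, since $M_\sigma$ is a
direct summand. Write $e\bmod t^{k_0}=uv$ with $u\in R$. By Weierstrass preparation, $u$ is a unit of
$R$ times a polynomial with nonzero constant term. After dividing $e$ by this unit,
\begin{equation}\label{eq:normal}
e_0,\dots,e_{k_0-1}\ \text{lie in $S^2$ and do not all vanish at $z=0$.}
\end{equation}

\medskip
\noindent\textbf{Step 4: the expansions at $y$ and $y'$.}
We have $\det(j+\Theta_0)=(j-j_0)(j-\kappa)$ with $\kappa=-j_0-\tr\Theta_0$. By \eqref{eq:small} and
the choice of $k_0$, Lemma~\ref{lem:divisors} applies to $\kappa$. Let $P_k$ be as in that lemma.
Starting from \eqref{eq:normal} and solving \eqref{eq:recursion} by Cramer's rule, we get by
induction
\begin{equation}\label{eq:denominator}
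P_k\,e_j\in S^2\qquad\text{for all }k\geq k_0\text{ and }j<k.
\end{equation}

The Frobenius structure identifies $D_\sigma$ with the completion of $D^s$ along $\{y'\}\times\cD$.
It matches the expansion of a section $d$ at $y$ with the expansion of $\varphi^{f'}(d)$ at $y'$.
Since $\varphi^{f'}(e)=\alpha^{f'/f}e$, the expansion of $e$ at $y'$ is
$\alpha^{-f'/f}\sum e_jt^j$. By \eqref{eq:normal} and $m>0$, its first $k_0$ coefficients lie in
$S[1/z]^2$ but do not all lie in $S^2$.

Write the projective module $D^s$ as a direct summand of a finite free module. The coordinates of
$e$ then restrict to functions on $\cB\times\Sp R$. The inclusion stays split after completing at
$y'$ and reducing modulo $t^{k_0}$. Therefore some coordinate $G\in\cO(\cB)\widehat\otimes_ER$ has
both of the following properties.
\begin{enumerate}
\item[(a)] For every $k\geq k_0$, the first $k$ Taylor coefficients of $P_kG$ at $y$ lie in $S$.
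\item[(b)] For some $i$, the $i$-th Taylor coefficient of $G$ at $y'$ lies in $az^{-\mu}+z^{1-\mu}S$,
with $\mu\geq1$ and $a\in E^\times$.
\end{enumerate}
Here (a) holds for every coordinate, by \eqref{eq:denominator}. We may take the Taylor coefficients
with respect to $X-y$ and $X-y'$, since the passage from $t$ to these parameters is defined over $E$.

\medskip
\noindent\textbf{Step 5: the contradiction.}
Expand $P_kG$ as a Laurent series in $z$, and let $\beta_k\in\cO(\cB)$ be the coefficient of
$z^{-\mu}$. Then $\|\beta_k\|\leq\|P_k\|\,\|G\|$. By (a), $\beta_k$ vanishes to order at least $k$
at $y$. By (b), its $i$-th Taylor coefficient at $y'$ is $aP_k(0)$. Lemmas~\ref{lem:divisors}
and~\ref{lem:schwarz} now give
\[
p^{-k/p^l}\ \leq\ \frac{|P_k(0)|}{\|P_k\|}\ \leq\ \frac{\|G\|}{|a|\,|y'|^{i}}\;c^k
\]
for infinitely many $k$. This contradicts \eqref{eq:l}. \qed

\begin{remark}
This remark is not used elsewhere. If $\kappa$ is constant or $\kappa(0)\notin\Z_p$, then all the
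$P_k$ are units on a small disc. The identity theorem can then replace the Schwarz lemma, much as in
\cite[\S5]{DL}. In the remaining case the zeros of the $P_k$ accumulate at the origin. The proofs in
\cite{DL,Zhu} do not meet this issue, because they invoke the statement that $\DdR$ commutes with
flat base change (\cite[\S3.1]{DL}, \cite[Proposition 1.1]{Zhu}). We avoid that statement because it
fails in general, as follows.

Take $K=\Qp(\mu_{p^3})$, $E=\Qp$ and $\delta=\exp(p^{-1}z\log\chi_{\mathrm{cyc}})$. By the Euler
characteristic formula, the finite $S$-module $H^1(G_K,S(\delta))$ contains a non-torsion class. Let
$0\to S(\delta)\to V\to S\to0$ be the corresponding extension. For almost all integers $j\geq1$, the
fibre at $z=-pj$ is a non-split extension of $\Qp$ by $\Qp(-j)$, so it is not de Rham
\cite[Example 3.9]{BK}. The image of $\DdR(V)\to K\otimes S$ thus vanishes at infinitely many
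points, and is zero. On the other hand, $z/p+j\in R^\times$ for all $j\in\Z$. So $\nabla$ is
bijective on $\Ddif(R(\delta))$, and $\DdR(V_R)\to K\otimes R$ is surjective.
\end{remark}

\section{The cuspidal Hilbert eigenvariety}\label{sec:eigen}

We return to the notation of the introduction, and put $g=[F:\Q]$. Since $\cD^*$ is reduced, we may
and do replace $\cE$ by its nilreduction.

\subsection{Recollections}
The space $\cW$ parametrizes continuous characters $(\nu,w)$ of
$H=\prod_{\fp\mid p}\cO_{F_\fp}^\times\times\Z_p^\times$. It is a finite disjoint union of open
polydiscs of dimension $g+1$, indexed by the characters of the torsion subgroup of $H$. A weight is
\emph{algebraic} if it has the form $(a,b)\mapsto b^w\prod_\tau\tau(a)^{\nu_\tau}$, where $\tau$ runs
over the embeddings $F\to E$ and $\nu_\tau,w\in\Z$. We then put $k_\tau=2\nu_\tau+w$, and call the
weight \emph{cohomological} if $\nu_\tau\leq0$ and $k_\tau\geq2$ for all $\tau$. We call a point of
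$\cE$ \emph{classical} if it comes from a classical cuspidal eigenform of cohomological weight and
Iwahori level at $p$.

We regard Hecke operators as functions on $\cE$, and write $e_\fp$ and $f_\fp$ for the ramification
index and residue degree of $\fp$. We use the following facts.
\begin{enumerate}
\item[(E1)] The function $U_p$ is a unit, and $(\wt,U_p^{-1})\colon\cE\to\cW\times\mathbb{A}^1$ is
finite.
\item[(E2)] The space $\cE$ is equidimensional of dimension $g+1$. It is covered by affinoid opens
that are finite over affinoid opens of $\cW$. Each irreducible component has Zariski open image in
$\cW$.
\item[(E3)] The function $U_p$ is the product of $\prod_{\fp\mid p}U_\fp^{e_\fp}$ and a unit of
$\cO(\cW)$. In particular each $U_\fp$ is a unit.
\item[(E4)] A point $x$ of cohomological weight is classical if
$k_\tau>e_\fp\bigl(v_p(U_\fp(x))+f_\fp\bigr)$ for all $\tau$ and $\fp$.
\end{enumerate}
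The first two hold for $\cE$ because it is built by the eigenvariety machine; see
\cite[Theorem 5.1]{AIP}, \cite[\S5]{Buz} and \cite[\S6.4]{Che}. For (E3) see \cite[\S4.3]{AIP}.
Fact (E4) is Bijakowski's classicality theorem \cite{Bij}; see also \cite[Theorem 5.1]{AIP}.

\subsection{Density of classical points}

\begin{proposition}\label{prop:dense}
The classical points are Zariski dense in every irreducible component of $\cE$.
\end{proposition}

\begin{proof}
For a real number $B$, let $\Lambda_B$ be the set of cohomological weights with all $k_\tau>B$. Let
$\cU\subset\cW$ be a connected affinoid open containing an algebraic weight $\chi$. We claim that
$\Lambda_B\cap\cU$ is Zariski dense in $\cU$. Choose linearly independent algebraic weights
$\chi_0,\dots,\chi_g$ in the open cone where $\nu_\tau<0<k_\tau$ for all $\tau$. For a sufficiently
divisible integer $q>0$, the formula
\[
(s_0,\dots,s_g)\longmapsto\chi\cdot\exp\Bigl(q\sum_is_i\log\chi_i\Bigr)
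\]
maps the closed unit polydisc into $\cU$. This map is \'etale at the origin, because the
$\log\chi_i$ form a basis of the tangent space $\Hom_{\mathrm{cont}}(H,E)$. It sends every point with
large positive integer coordinates into $\Lambda_B$. Such points are Zariski dense in the polydisc
and $\cO(\cU)$ is a domain, so the claim follows.

The torsion subgroups of $\cO_{F_\fp}^\times$ and $\Z_p^\times$ are cyclic, and a field embedding
restricts to a faithful character on each. So every component of $\cW$ contains an algebraic weight.
By the claim, algebraic weights are Zariski dense in $\cW$.

Let $Z$ be an irreducible component of $\cE$. By (E2), it contains a point of algebraic weight, and
this point lies in an affinoid open $\Omega\subset\cE$ that is finite over some $\cU$ as above. For
dimension reasons, $Z\cap\Omega\to\cU$ is surjective. The $v_p(U_\fp)$ are bounded on $\Omega$ by
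(E3). So by (E4), for large $B$ all points of $\Omega$ above $\Lambda_B$ are classical. The Zariski
closure of the classical points of $Z\cap\Omega$ therefore maps onto $\cU$, and has dimension $g+1$.
As $Z$ is irreducible of that dimension, the proposition follows.
\end{proof}

\section{Galois representations on the eigenvariety}\label{sec:galois}

\subsection{The pseudo-character}
By \cite[Theorem 5.1]{AIP}, there is a continuous two-dimensional pseudo-character
$T\colon G_F\to\cO(\cE)$ that interpolates the Galois representations of classical eigenforms. For
$x\in\cE$, let $\rho_x$ be the continuous semisimple representation with trace $T_x$, over a finite
extension of $k(x)$.

The definition of $U_\fp$ involves a totally positive $\varpi_\fp\in F$ that is a uniformizer at
$\fp$ and a unit at the other primes above $p$. Let $\nu_\fp\colon\cO_{F_\fp}^\times\to\cO(\cW)^\times$
be the universal character. Extend it by $\varpi_\fp\mapsto1$, and let $\eta_\fp$ be the
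corresponding character of $G_{F_\fp}$. Put
\[
\alpha_\fp=U_\fp\prod_{\fq\mid p,\ \fq\neq\fp}\nu_\fq(\varpi_\fp)^{-1}\in\cO(\cE)^\times,
\qquad
V_{\fp,x}=\rho_x|_{G_{F_\fp}}\otimes\eta_{\fp,\wt(x)}^{-1}.
\]
These are the normalizations of \cite[\S7]{Zhu}. The formulas matter only in that $\eta_\fp$ and the
unit $\alpha_\fp/U_\fp$ come from $\cW$. We quote the following standard facts on Hilbert
eigenforms: see \cite{Tay} for irreducibility, and \cite{Sai,Ski,TLiu} for local--global
compatibility at $p$.

\begin{theorem}\label{thm:classical}
If $x$ is classical, then $\rho_x$ is odd and absolutely irreducible. For each $\fp\mid p$, the
representation $V_{\fp,x}$ is de Rham with Hodge--Tate weights $0$ and $1-k_\tau$ at each embedding
$\tau$ of $F_\fp$, and $\alpha_\fp(x)$ is an eigenvalue of $\varphi^{f_\fp}$ on $\Dcrys(V_{\fp,x})$.
\end{theorem}

Fix a complex conjugation $c_\infty\in G_F$. By Proposition~\ref{prop:dense}, $T(c_\infty)=0$.
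Following Wiles, define functions on $\cE$ by
\[
a(\gamma)=\frac{T(\gamma)+T(c_\infty\gamma)}{2},\qquad
d(\gamma)=\frac{T(\gamma)-T(c_\infty\gamma)}{2},\qquad
\xi(\gamma,\gamma')=a(\gamma\gamma')-a(\gamma)a(\gamma').
\]
At a point $x$, choose a basis with $\rho_x(c_\infty)=\diag(1,-1)$. Then
\begin{equation}\label{eq:entries}
\rho_x(\gamma)=\begin{pmatrix}a(\gamma)(x)&b_x(\gamma)\\ b'_x(\gamma)&d(\gamma)(x)\end{pmatrix},
\qquad \xi(\gamma,\gamma')(x)=b_x(\gamma)\,b'_x(\gamma').
\end{equation}
A line stable under $\rho_x$ must be an eigenline of $c_\infty$. So the set $\cN$ of points where
$\rho_x$ is not absolutely irreducible is the common zero locus of the $\xi(\gamma,\gamma')$. It
contains no classical point, hence no irreducible component, and so it is nowhere dense in $\cE$.

\subsection{Periods at every point}

\begin{proposition}\label{prop:pointwise}
For all $x\in\cE$ and $\fp\mid p$, we have $\Per(V_{\fp,x},\alpha_\fp(x))\neq0$.
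\end{proposition}

\begin{proof}
Fix $\fp$, and let $\Sigma$ be the set of points where the assertion holds. It contains the
classical points, by Theorems~\ref{thm:classical} and~\ref{thm:berger}(2).

Let $\Omega\subset\cE$ be an affinoid open. By \cite[Lemma 7.8.11]{BCh}, a continuous
pseudo-character on a reduced affinoid becomes the trace of a family of representations after a
finite dominant cover and a blow-up. So there are a proper surjection $\pi\colon Y\to\Omega$ and a
rank two family $W$ on $Y$ with trace $\pi^*T$. Let $Y'\subset Y$ be the set where the fibre of
$W|_{G_{F_\fp}}\otimes\eta_\fp^{-1}$ has a nonzero period with eigenvalue $\pi^*\alpha_\fp$. It is
Zariski closed by Lemma~\ref{lem:periods}(1), and so is $\pi(Y')$, since $\pi$ is proper.

Up to extension of scalars, $W_y$ has semisimplification $\rho_{\pi(y)}$, and is isomorphic to
$\rho_{\pi(y)}$ if $\pi(y)\notin\cN$. As $\Per$ is left exact, this gives
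\[
(\Sigma\cap\Omega)\setminus\cN\ \subset\ \pi(Y')\ \subset\ \Sigma\cap\Omega .
\]
Hence $(\Sigma\cup\cN)\cap\Omega=\pi(Y')\cup(\cN\cap\Omega)$ is Zariski closed in $\Omega$, for every
$\Omega$. By Proposition~\ref{prop:dense}, $\Sigma\cup\cN=\cE$. The closed set $\pi(Y')$ thus
contains the Zariski dense set $\Omega\setminus\cN$. So $\Omega=\pi(Y')\subset\Sigma$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Let $h$ and $h'$ be as in Theorem~\ref{thm:main}, and put $S=\cO(\cD)=E'\langle z\rangle$.

\begin{lemma}\label{lem:realize}
On some closed disc $\cD_1\subset\cD$ around $0$, there is a continuous representation
$\rho\colon G_F\to\mathrm{GL}_2(\cO(\cD_1))$ whose fibre at each $x\neq0$ is isomorphic to
$\rho_{h(x)}$ after extension of scalars.
\end{lemma}

\begin{proof}
Since $G_F$ is compact, each $h^*T(\gamma)$ is bounded by $1$, and so lies in $S$ by
Lemma~\ref{lem:disc}. The map $h^*T\colon G_F\to S$ is continuous, because the norm of $S$ is the
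supremum norm on the circle $|z|=1$. So $a$, $d$ and $\xi$ pull back to continuous $S$-valued
functions, for which we keep the same names.

If $\xi=0$, take $\rho=\diag(a,d)$. Otherwise choose $\xi_0=\xi(\gamma_0,\gamma_1)$ with the least
possible order of vanishing at $0$. Choose $\cD_1$ so that $\xi_0$ has no zero on
$\cD_1\setminus\{0\}$. Then
\[
\rho(\gamma)=\begin{pmatrix}a(\gamma)&\xi(\gamma,\gamma_1)/\xi_0\\
\xi(\gamma_0,\gamma)&d(\gamma)\end{pmatrix}
\]
has entries in $\cO(\cD_1)$ and is continuous in $\gamma$. By \eqref{eq:entries}, its value at
$x\neq0$ is the conjugate of $\rho_{h(x)}(\gamma)$ by $\diag(1,b_{h(x)}(\gamma_0))$. In both cases
$\rho$ is a homomorphism, since it is one at every $x\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\cD_1$ and $\rho$ as in Lemma~\ref{lem:realize}, with the radius of $\cD_1$ a power of $p$. Let
$\fp\mid p$. By Proposition~\ref{prop:pointwise}, Theorem~\ref{thm:local} applies over $\cD_1$ to
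the family $\rho|_{G_{F_\fp}}\otimes(h')^*\eta_\fp^{-1}$ and the function $h^*\alpha_\fp$. So
$h^*\alpha_\fp^{-1}$ extends across the origin. Units of $\cO(\cW)$ pull back under $h'$ to units of
$S$. Hence $h^*U_\fp^{-1}\in S$ for every $\fp$, and (E3) gives $h^*U_p^{-1}\in S$.

We obtain a morphism $(h',h^*U_p^{-1})\colon\cD\to\cW\times\mathbb{A}^1$. By (E1), the fibre product
$\cE\times_{\cW\times\mathbb{A}^1}\cD$ is $\Sp S'$ for a finite $S$-algebra $S'$. The morphism $h$
gives a section of it over $\cD^*$, that is, a map of $S$-algebras $S'\to\cO(\cD^*)$. Every function
in the image is integral over $S$, hence bounded, hence in $S$ by Lemma~\ref{lem:disc}. So the
section extends to $\cD$. Its composite with $\Sp S'\to\cE$ is the required $\widetilde h$.
\end{proof}

\end{document}
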